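\documentclass[letterpaper,12pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\vt}{\mathbf{t}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\mathrm{e}}

\begin{document}

\title[Distances in minimal spanning trees]{A universal $n^{1/3}$ lower bound for distances in minimal spanning trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

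\begin{abstract}
Distances in the random minimal spanning tree of the complete graph on $n$ vertices have order $n^{1/3}$, and the same order is predicted for a large class of networks. We show that no vertex-transitive graph has a mean distance of smaller order. On every connected transitive graph with $n$ vertices, the tree path between two uniform vertices contains at least $n^{1/3}$ vertices in expectation, and even in geometric mean. Nothing is assumed about degree, dimension or critical percolation. We also prove that minimal spanning forest paths in $\bZ^d$ have growth exponent at least $d/3$, and we obtain the bound $(n/\re)^{1/3}$ for the Euclidean minimal spanning tree on tori of every dimension. For rank-one random graphs the method yields the predicted exponents as lower bounds, both with finite third moment and with heavy tails. All of these follow from one inequality, valid on arbitrary finite graphs, which strengthens the tree-graph inequality of Aizenman and Newman. It is proved by showing that an entropy functional of three paths is concave in each edge probability.
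\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

When the costs of the links in a network are spread over many orders of magnitude, the cheapest route between two vertices follows the minimal spanning tree (MST). Physicists call this \emph{strong disorder}. The basic question is how many links such a route uses. On the basis of simulations, Braunstein et al.\ \cite{BBCHS} predicted the answer $n^{1/3}$ for random networks on $n$ vertices whose degrees have a finite third moment. We study the question for the following model.

\smallskip
\noindent{\bf MST of a transitive graph:} Let $G$ be a connected graph on $n$ vertices whose automorphism group acts transitively on the vertices. Give the edges i.i.d.\ Uniform$[0,1]$ costs and take the spanning tree of least total cost. Write $N(x,y)$ for the number of vertices on the tree path from $x$ to $y$, so that the tree distance is $N(x,y)-1$.
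\smallskip

Examples include the complete graph, the hypercube, the discrete torus in any dimension, and every finite Cayley graph. We also treat percolation clusters, the minimal spanning forest of $\bZ^d$, the Euclidean MST, and rank-one inhomogeneous random graphs.

\subsection{Distances and the exponent $1/3$}
Most of what is known concerns particular families of graphs.
\begin{enumerate}[\upshape (i)]
\item {\bf Mean-field graphs:} The MST of the complete graph has expected diameter of order $n^{1/3}$ \cite{ABR} and has a scaling limit \cite{ABGM}. The random $3$-regular graph has the same limit up to a constant factor \cite{AS}. For rank-one models, the order $n^{1/3}$ is obtained under moment conditions in \cite{Saf}. For degree exponent $\tau\in(3,4)$ the order is $n^{(\tau-3)/(\tau-1)}$ \cite{BS}.
\item {\bf Lattices:} In the plane, the curves in scaling limits of the MST have dimension strictly between $1$ and $2$ \cite{ABNW,GPS}. The path dimension is predicted to be $2$ for $d\ge6$, and $2-\eps/7+O(\eps^2)$ for $d=6-\eps$ \cite{JR}. For $d\geq 11$ the minimal spanning forest has recently been shown to be disconnected \cite{MSF}.
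\end{enumerate}

\subsection{Motivation and outline}
The aim of this paper is to prove that \emph{the mean-field exponent $1/3$ is a lower bound on every transitive graph}. There are two reasons to look for such a statement.
\begin{enumerate}[\upshape (a)]
\item {\bf Universality in strong disorder:} The prediction of \cite{BBCHS} was one of the two motivations of Bhamidi, Sen and Wang \cite{BSW}, who found the continuum limit of critical rank-one graphs (see \cite{BDW} for weaker assumptions). The usual route to the MST passes through results of this kind: one describes the critical percolation clusters and then follows them as they merge. This has to be done model by model. It is also unavailable where the critical exponents are unknown, as on the nearest-neighbor torus in dimensions $4$ to $10$. One would like a reason for the exponent that does not depend on the model.
\item {\bf Mean-field bounds:} Several critical exponents of percolation are bounded by their mean-field values on all transitive graphs, see e.g.\ \cite{AN}. For the \emph{uniform} spanning tree, Benjamini and Kozma \cite{BK} asked whether the mean distance on a transitive graph is always at least of order $\sqrt n$. Cai \cite{Cai} recently proved that it is. Theorem \ref{thm:transitive} answers the corresponding question for the minimal spanning tree.
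\end{enumerate}

\noindent{\bf Organization of the paper:} Section \ref{sec:prelim} sets up a general model. The results are stated in Section \ref{sec:results}, their sharpness is examined in Section \ref{sec:examples}, and Section \ref{sec:disc} discusses related work and limitations. The proofs begin in Section \ref{sec:outline}. The main step is in Section \ref{sec:entropy}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
We write $|A|$ for the cardinality of a set, and $\E[Z;A]$ for $\E[Z\ind_A]$. Logarithms are natural, and $0\log0=0$. Put
\[
h(s):=-s\log s-(1-s)\log(1-s),\qquad \kappa(s):=\exp\big(h(s)/s\big)\quad(0<s\le1),
\]
with $h(0)=0$. Then $\kappa(1)=1$. Since $-(1-s)\log(1-s)\le s$, we also have $\kappa(s)\le \re/s$.

\subsection{Random networks and minimal spanning forests}
A \emph{random network} consists of a finite loopless multigraph $(V,E)$ and the following mutually independent random variables.
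\begin{enumerate}[\upshape (i)]
\item Each vertex $v$ is \emph{present} with probability $\rho_v\in(0,1]$.
\item Each edge $e$ has a \emph{cost} $\xi_e\in\bR\cup\{\infty\}$. The laws of the costs are arbitrary, except that the finite costs must be almost surely distinct.
\end{enumerate}
An edge is present if its cost is finite and both of its endpoints are present. Infinite costs allow us to include bond percolation and all random graphs with independent edges. Random vertices are needed only for the Euclidean MST, and the reader may take $\rho_v\equiv1$ on a first reading.

The \emph{minimal spanning forest} $\cF$ consists of the present vertices, together with those present edges whose endpoints are not joined by a path of cheaper present edges. On each component of the graph of present vertices and edges, it is the MST of that component. The same rule, applied to $\bZ^d$ with i.i.d.\ uniform costs, defines the minimal spanning forest of $\bZ^d$ \cite{LPS}.

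A random network is \emph{homogeneous} if some group of automorphisms acts transitively on $V$ and preserves both $(\rho_v)$ and the laws of the costs. The law of $\cF$ is then invariant under this group.

\subsection{Paths, medians and susceptibilities}
We regard a path as the set of its vertices and edges. A single vertex is a path. Write $x\con y$ if $x$ and $y$ are present and lie in the same tree of $\cF$. In that case $\gamma_{xy}$ is the path between them in $\cF$, and $N(x,y)$ is its number of vertices. Otherwise $\gamma_{xy}=\emptyset$ and $N(x,y)=\infty$.

Suppose $x\con y\con z$. Then exactly one vertex lies on all of $\gamma_{xy},\gamma_{yz},\gamma_{zx}$. It is called the \emph{median} of $x,y,z$. Moreover,
\begin{equation}\label{eq:two}
\text{every other vertex, and every edge, lies on none or exactly two of these paths.}
\end{equation}
This remains true when $x,y,z$ are not distinct.

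Let $\cC(x):=\{y:x\con y\}$. The susceptibilities and the total path length are
\begin{equation}\label{eq:susc}
S_k:=\E\sum_{\cC}|\cC|^k\quad(k=2,3),\qquad D:=\sum_{x,y\in V}\E\big[N(x,y);\,x\con y\big],
\end{equation}
where $\cC$ runs over the vertex sets of the trees of $\cF$.

\section{Results}\label{sec:results}

Section \ref{sec:res-dist} contains the lower bounds on distances. Section \ref{sec:res-ineq} contains the general inequality from which they follow.

\subsection{Lower bounds on distances}\label{sec:res-dist}
Throughout, the vertices $X$ and $Y$ are independent of each other and of the network.

\begin{thm}[Transitive graphs]\label{thm:transitive}
Let $G$ be a connected vertex-transitive graph on $n$ vertices with i.i.d.\ continuous edge costs, and let $X,Y$ be uniform vertices. Then
\[
\E N(X,Y)\ \ge\ \exp\big(\E\log N(X,Y)\big)\ \ge\ n^{1/3}.
\]
In particular, the expected diameter of the MST is at least $n^{1/3}-1$.
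\end{thm}

By \cite{ABR}, the complete graph attains this bound up to a constant factor. The logarithmic form of the bound gives information on the distribution of $N(X,Y)$ as well.

\begin{cor}\label{cor:prob}
In the setting of Theorem \ref{thm:transitive}, the following hold.
\begin{enumerate}[\upshape (i)]
\item For $0<\eps\le1/3$ we have $\pr\big(N(X,Y)\ge n^{1/3-\eps}\big)\ge\eps$.
\item If $\E N(X,Y)\le Kn^{1/3}$, then for $0<\eps<1$,
\[
\pr\big(N(X,Y)\le\eps n^{1/3}\big)\le\frac{\log(1+K)}{\log(1/\eps)}.
\]
\end{enumerate}
\end{cor}

By (ii), an upper bound of order $n^{1/3}$ on the mean distance already implies that typical distances have exactly that order.

For the torus $(\bZ/L\bZ)^d$, Theorem \ref{thm:transitive} gives the bound $L^{d/3}$. The same exponent holds in infinite volume.

\begin{thm}[The lattice]\label{thm:lattice}
Let $d,L\ge1$ and let $X,Y$ be uniform in $\{1,\dots,L\}^d$. In the minimal spanning forest of $\bZ^d$,
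\[
\E\log N(X,Y)\ \ge\ \frac d3\,\log\frac L2.
\]
\end{thm}

\begin{rem}
For $d=4,5,6$ the lower bounds on the growth exponent are $4/3$, $5/3$ and $2$. Simulations \cite{SM} give about $1.65$ and $1.86$ for $d=4,5$. For $d=6$ the bound equals the predicted value \cite{JR}. When the forest is disconnected, the left side is infinite for large $L$, and the informative statement is the one for the torus.
\end{rem}

\begin{thm}[Euclidean MST]\label{thm:euclid}
Let $d\geq1$ and $n>0$. Let $\eta$ be a Poisson process of intensity $n$ on the flat torus $\bR^d/\bZ^d$. In the MST of $\eta$, with the distances between points as costs,
\[
\E\sum_{x,y\in\eta}N(x,y)\ \ge\ (n/\re)^{1/3}\;\E\big[|\eta|^2\big].
\]
\end{thm}

Symmetry is not essential to the method. Consider a random graph on $\{1,\dots,n\}$ in which the edges $\{i,j\}$ are present independently with probabilities $p_{ij}<1$. The present edges receive i.i.d.\ uniform costs.

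\begin{ass}\label{ass:rank}
There are weights $w_1,\dots,w_n>0$ and a constant $K\ge1$ with the following properties.
\begin{enumerate}[\upshape (a)]
\item {\bf Rank-one bounds:} $K^{-1}w_iw_j/n\le p_{ij}/(1-p_{ij})\le Kw_iw_j/n$ for all $i\neq j$.
\item {\bf Normalization:} $\sum_iw_i\le Kn$, and at least $n/K$ of the weights lie in $[1/K,K]$.
\end{enumerate}
\end{ass}

The Norros--Reittu model studied in \cite{BSW} has $p_{ij}=1-\exp(-w_iw_j/\sum_kw_k)$. It satisfies this assumption, with $K$ independent of $n$, whenever $\sum_iw_i$ and $\sum_iw_i^2$ are both of order $n$.

\begin{thm}[Rank-one graphs]\label{thm:rank}
Under Assumption \ref{ass:rank} there is $c=c(K)>0$ such that
\[
D\ \ge\ c\,n\,\Big(S_3\Big/\sum_iw_i^3\Big)^{2/3}.
\]
In particular, suppose that with probability at least $1/2$ some component has at least $\theta n$ vertices. Then, for uniform $X,Y$,
\[
\E\big[N(X,Y)\,\big|\,X\con Y\big]\ \ge\ \frac{c\,\theta^2}{2}\;n\,\Big(\sum_iw_i^3\Big)^{-2/3}.
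\]
\end{thm}

\begin{rem}
If the third moment of the weights is bounded, the right side has order $n^{1/3}$. If $w_i$ is of order $(n/i)^{1/(\tau-1)}$ with $\tau\in(3,4)$, it has order $n^{(\tau-3)/(\tau-1)}$. These are the two exponents predicted in \cite{BBCHS} and studied in \cite{Saf,BS}. Here both come from the same inequality.
\end{rem}

\subsection{A three-path inequality}\label{sec:res-ineq}
Let $\phi$ be a strictly positive function on the paths of a random network, and define
\[
b_{xy}(v):=\pr(v\in\gamma_{xy}),\qquad b^\phi_{xy}(v):=\E\big[\phi(\gamma_{xy});\,v\in\gamma_{xy}\big].
\]

\begin{thm}[Three-path inequality]\label{thm:three}
In every random network, for all $x,y,z\in V$,
\begin{equation}\label{eq:three}
\pr(x\con y\con z)\ \le\ \sum_{v\in V}\sqrt{\kappa(\rho_v)\,b_{xy}(v)\,b_{yz}(v)\,b_{zx}(v)}.
\end{equation}
More generally, if the event $A=\{x\con y\con z\}$ has positive probability, then for every $\phi$,
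\begin{equation}\label{eq:three-phi}
\begin{split}
&\pr(A)\exp\Big(\tfrac12\,\E\big[\log\big(\phi(\gamma_{xy})\phi(\gamma_{yz})\phi(\gamma_{zx})\big)\,\big|\,A\big]\Big)\\
&\hspace{4cm}\le\ \sum_{v\in V}\sqrt{\kappa(\rho_v)\,b^\phi_{xy}(v)\,b^\phi_{yz}(v)\,b^\phi_{zx}(v)}.
\end{split}
\end{equation}
\end{thm}

\begin{rem}
Suppose $\rho_v\equiv1$, so that $\kappa(\rho_v)=1$. If $v\in\gamma_{xy}$, then $v$ is joined to $x$ and to $y$ by edge-disjoint paths. The BK inequality \cite{vdBK} therefore gives
\begin{equation}\label{eq:bk}
b_{xy}(v)\le\pr(x\con v)\,\pr(y\con v).
\end{equation}
Inserting this in \eqref{eq:three} recovers the tree-graph inequality of Aizenman and Newman \cite{AN},
\[
\pr(x\con y\con z)\le\sum_v\pr(x\con v)\pr(y\con v)\pr(z\con v).
\]
That inequality says nothing when the graph is always connected, whereas \eqref{eq:three} retains its content.
\end{rem}

Under symmetry, Theorem \ref{thm:three} bounds distances in terms of cluster sizes, at every percolation parameter.

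\begin{thm}[Distances and susceptibility]\label{thm:susc}\
\begin{enumerate}[\upshape (i)]
\item In a homogeneous random network with $\rho_v\equiv\rho$, we have $\kappa(\rho)\,D^3\ge |V|\,S_3^2$.
\item Consider Bernoulli bond percolation with i.i.d.\ uniform costs on the open edges, and fix a vertex $o$. Assume that the graph is finite and transitive, or that it is a locally finite Cayley graph and $\E|\cC(o)|<\infty$. Then
\begin{equation}\label{eq:perc}
\E\big[|\cC(o)|^2\big]\ \le\ \Big(\E\sum_{y\in\cC(o)}N(o,y)\Big)^{3/2}.
\end{equation}
\end{enumerate}
\end{thm}

\section{Sharpness of the inequality}\label{sec:examples}

The examples in this section are not used in the proofs.

\subsection{Cases of equality}
If the underlying graph is a tree and $\rho_v\equiv1$, then \eqref{eq:three} is an equality. Only the median contributes to the sum, and by \eqref{eq:two} the probability of each relevant edge appears twice under the square root.

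The inequality \eqref{eq:perc} is asymptotically an equality throughout the subcritical phase of the Erd\H{o}s--R\'enyi graph. With edge probability $\lambda/n$ and $\lambda<1$, the cluster of $o$ converges to a Poisson$(\lambda)$ branching process. Its total size has second moment $(1-\lambda)^{-3}$, while $\sum_{k\ge0}(k+1)\lambda^k=(1-\lambda)^{-2}$.

Now take a star with leaves $x,y,z$ in which only the center is random, and is present with probability $\rho$. The two sides of \eqref{eq:three} are $\rho$ and $\kappa(\rho)^{1/2}\rho^{3/2}$. So $\kappa$ is optimal up to a factor $\re$.

\subsection{The inequality does not hold term by term}\label{sec:counter}
The left side of \eqref{eq:three} equals $\sum_v\pr(v\text{ is the median})$. It is natural to try to compare the two sums vertex by vertex. This fails, even up to a constant.

Join a vertex $o$ to each of $x,y,z$ by an expensive edge that is always present. Add $M$ further vertices, and join each to $x,y,z$ by cheap edges that are present with probability $1/5$. The median is $o$ exactly when none of the $M$ vertices has two or more present edges. This has probability $0.896^M$. If $o\in\gamma_{xy}$, then the cheap edges connect $x$ to neither of $y,z$, or they connect $y$ to neither of $x,z$. Hence $b_{xy}(o)\le2\cdot0.928^M$. Since $0.928^{3/2}<0.894$,
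\[
\frac{\pr(o\text{ is the median})}{\sqrt{b_{xy}(o)\,b_{yz}(o)\,b_{zx}(o)}}\longrightarrow\infty\qquad\text{as }M\to\infty.
\]

\section{Discussion}\label{sec:disc}

\begin{enumerate}[\upshape (a)]
\item {\bf Relevance of the results:} The MST contains the MST of each percolation cluster. A lower bound on its diameter therefore follows whenever critical clusters are known to have diameter of order $n^{1/3}$, as on high-dimensional tori \cite{HH} and the hypercube \cite{BBN}. Those results depend on first establishing mean-field critical behavior. Theorem \ref{thm:transitive} does not even locate the critical point, and it applies equally to graphs that are not mean-field. For the nearest-neighbor torus with $7\le d\le10$ it gives the conjectured order, although the triangle condition is not known there.

\item {\bf Connection to existing results:} The closest statement is the theorem of Cai \cite{Cai}. From an inequality for weighted uniform spanning trees, that paper derives the bound $\sqrt n-1$ on transitive graphs, and the bound $3/2$ on the growth exponent of three-dimensional loop-erased random walk. The law of the MST has no determinantal description, and Section \ref{sec:counter} shows that the natural bound at a single vertex is false for it.

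The shape of \eqref{eq:three} resembles Gladkov's inequality \cite{Gla},
\[
\pr(x\con y\con z)^2\le8\,\pr(x\con y)\,\pr(y\con z)\,\pr(z\con x).
\]
The principle that independent edges cannot imitate one switch joining three vertices at once is due to Gladkov and Zimin \cite{GZ}. Those papers use decision trees. Our proof expresses the same principle through entropy. In the connected case, the entropy inequality \eqref{eq:mmi} has the form of the ``monogamy of mutual information'' satisfied by minimal cuts \cite{HHM}.

\item {\bf Importance of the assumptions, and what remains open:} Theorem \ref{thm:transitive} needs some homogeneity, since a binary tree is its own MST and has logarithmic diameter. No matching upper bound holds for all transitive graphs, as the cycle shows. We prove no upper bounds or scaling limits. Our bounds concern averages of $N$ and of $\log N$. We do not know whether $\pr(N(X,Y)\le\eps n^{1/3})$ tends to $0$ with $\eps$ uniformly over all transitive graphs. Corollary \ref{cor:prob}(ii) gives this only when the mean distance has order $n^{1/3}$.
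\end{enumerate}

\section{Proof preliminaries and outline}\label{sec:outline}

\subsection{Outline of proof}
A vertex $v$ lies on $\gamma_{xy}$ when it has two disjoint arms in the forest, leading to $x$ and $y$. It is the median of $x,y,z$ when it has three. Imagine that the arms to uniformly chosen vertices were independent. The two probabilities would then be the edge density and the triangle density of the graph whose vertices are arms, with adjacency meaning disjointness. A triangle density is at most the edge density to the power $3/2$. On a transitive graph this would read $1/n\le(\E N(X,Y)/n)^{3/2}$, which is the desired bound.

The arms are not independent, and by Section \ref{sec:counter} the comparison can fail at individual vertices. We show that it holds on average, in the sense of entropy. When all vertices are present and $x,y,z$ are always connected, the statement is
\begin{equation}\label{eq:mmi}
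H(\gamma_{xy})+H(\gamma_{yz})+H(\gamma_{zx})\ \le\ 2H(\gamma_{xy},\gamma_{yz},\gamma_{zx}),
\end{equation}
where $H$ is Shannon entropy. It rests on two facts. If adding an edge changes a path, then the new path contains that edge. And by \eqref{eq:two}, no edge lies on all three paths.

Section \ref{sec:entropy} proves a general form of \eqref{eq:mmi}. Section \ref{sec:three} deduces Theorem \ref{thm:three}, and Section \ref{sec:finish} derives the remaining results.

\subsection{Two elementary lemmas}

\begin{lem}\label{lem:hered}
Let $G$ be a finite multigraph with distinct finite edge costs, and let $G'$ be a subgraph. If the path $\gamma_{xy}$ of $G$ is empty or is contained in $G'$, then $\gamma_{xy}$ is the same in $G$ and $G'$. For a nonempty path this also holds when $G=\bZ^d$.
\end{lem}
\begin{proof}
If $x$ and $y$ are not connected in $G$, they are not connected in $G'$. If the endpoints of an edge are not joined by cheaper edges in $G$, the same is true in $G'$. So a forest path of $G$ that lies in $G'$ is a forest path of $G'$.
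\end{proof}

The next lemma is the weighted form of the bound on triangle densities. It is a classical inequality of Loomis--Whitney type, see \cite{LW,Fri}.

\begin{lem}\label{lem:lw}
For nonnegative arrays indexed by finite or countable sets,
\[
\sum_{a,b,c}\sqrt{f_1(b,c)\,f_2(c,a)\,f_3(a,b)}\ \le\ \Big(\sum f_1\cdot\sum f_2\cdot\sum f_3\Big)^{1/2}.
\]
\end{lem}
\begin{proof}
Apply the Cauchy--Schwarz inequality first to the sum over $c$, and then to the sum over $(a,b)$.
\end{proof}

\section{An entropy inequality for three paths}\label{sec:entropy}

In this section we work with a \emph{Bernoulli network}. The edges of a finite loopless multigraph $(V,E)$ have fixed distinct costs. The elements of $I:=V\cup E$ are called \emph{items}. Each item $i$ is open with probability $p_i\in[0,1]$, independently of the others, and $\omega\subseteq I$ is the set of open items. A vertex is present if it is open. An edge is present if it and both of its endpoints are open.

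Fix $x,y,z\in V$ and write
\[
\Gamma=(\gamma_1,\gamma_2,\gamma_3):=(\gamma_{yz},\gamma_{zx},\gamma_{xy}),\qquad A:=\{x\con y\con z\}.
\]
The event $A$ is increasing in $\omega$. On $A$, let $m$ be the median. A \emph{tripod} is a possible value $\vt=(g_1,g_2,g_3)$ of $\Gamma$ on $A$, and we write $i\in\vt$ for $i\in g_1\cup g_2\cup g_3$. For tripods $\vt$, nonempty paths $g$ and $k\in\{1,2,3\}$, put
\[
\pi(\vt):=\pr(\Gamma=\vt),\qquad \beta_k(g):=\pr(\gamma_k=g),
\]
\[
\alpha_k(g):=\pr(\gamma_k=g,\,A)=\sum_{\vt:\,g_k=g}\pi(\vt).
\]

\begin{prop}\label{prop:entropy}
In every Bernoulli network,
\begin{equation}\label{eq:entropy}
\E\left[\log\frac{\kappa(p_m)\,\beta_1(\gamma_1)\,\beta_2(\gamma_2)\,\beta_3(\gamma_3)}{\pi(\Gamma)^2}\,;\ A\right]\ \ge\ 0.
\end{equation}
\end{prop}

When all vertices are open and $\pr(A)=1$, this is \eqref{eq:mmi}.

\subsection{Reduction to concavity}
For $i\in I$, let $M_i$ be the probability that the configuration $\omega\cup\{i\}$ lies in $A$ and has median $i$. Then $M_i$ does not depend on $p_i$, it vanishes if $i$ is an edge, and $\pr(A,\,m=i)=p_iM_i$. The left side of \eqref{eq:entropy} therefore equals
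\begin{equation}\label{eq:psi}
\Psi(p):=\sum_{k=1}^3\sum_g\alpha_k(g)\log\beta_k(g)\ -\ 2\sum_{\vt}\pi(\vt)\log\pi(\vt)\ +\ \sum_{j\in I}h(p_j)M_j.
\end{equation}
All the probabilities here are polynomials in $p=(p_i)_{i\in I}$, and they are affine in each coordinate. Since $0\le\alpha_k(g)\le\beta_k(g)$, the function $\Psi$ is continuous on $[0,1]^I$.

\begin{lem}\label{lem:concave}
The function $\Psi$ is concave in each coordinate when the other coordinates are held fixed.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:entropy}]
By Lemma \ref{lem:concave} we can move the coordinates of $p$ to $0$ or $1$, one at a time, without increasing $\Psi$. At a corner of the cube the configuration is deterministic, so every term of \eqref{eq:psi} vanishes. Hence $\Psi\ge0$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:concave}}
Fix $i\in I$ and all the coordinates other than $s:=p_i$. Primes denote derivatives in $s$. By continuity it suffices to show that $\Psi''\le0$ for $0<s<1$.

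Each of $\alpha_k(g)$, $\beta_k(g)$ and $\pi(\vt)$ is either identically zero or strictly positive on $(0,1)$. We omit the terms in which $\alpha_k(g)$ or $\pi(\vt)$ vanishes identically. For positive affine functions $\alpha,\beta,\pi$ of $s$,
\begin{equation}\label{eq:second}
(\alpha\log\beta)''=2\alpha'\,\frac{\beta'}{\beta}-\alpha\Big(\frac{\beta'}{\beta}\Big)^2,\qquad(\pi\log\pi)''=\frac{(\pi')^2}{\pi}.
\end{equation}

Superscripts $0$ and $1$ will refer to the configurations $\omega\setminus\{i\}$ and $\omega\cup\{i\}$. Their joint law does not depend on $s$. For example,
\[
\pi(\vt)=(1-s)\,\pr(\Gamma^0=\vt)+s\,\pr(\Gamma^1=\vt).
\]
We have $A^0\subseteq A^1$ and $i\notin\gamma_k^0$. Lemma \ref{lem:hered} gives
\begin{equation}\label{eq:change}
i\notin\gamma^1_k\quad\Longrightarrow\quad\gamma_k^1=\gamma_k^0.
\end{equation}

Write $\Psi=\Psi_{\rm in}+\Psi_{\rm out}+\Psi_{\rm med}$. Here $\Psi_{\rm in}$ collects the terms of the first two sums in \eqref{eq:psi} with $i\in g$ or $i\in\vt$. The part $\Psi_{\rm out}$ collects the other terms of those two sums, and $\Psi_{\rm med}$ is the third sum.

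\medskip
\noindent{\bf Step 1: Paths and tripods that contain $i$.}
If $i\in g$, then $\alpha_k(g)$ and $\beta_k(g)$ are both proportional to $s$. If $i\in\vt$, so is $\pi(\vt)$. By \eqref{eq:second},
\[
\big(\alpha_k(g)\log\beta_k(g)\big)''=\frac{\pr(\gamma_k^1=g,\,A^1)}{s},\qquad
\big(\pi(\vt)\log\pi(\vt)\big)''=\frac{\pr(\Gamma^1=\vt)}{s}.
\]
Summing these and using \eqref{eq:two}, we obtain
\begin{equation}\label{eq:in}
\Psi_{\rm in}''=\frac1s\,\E\Big[\sum_{k=1}^3\ind\{i\in\gamma_k^1\}-2\cdot\ind\{i\in\Gamma^1\}\,;\ A^1\Big]=\frac{M_i}{s}.
\end{equation}

\medskip
\noindent{\bf Step 2: Tripods that avoid $i$.}
For a tripod $\vt=(g_1,g_2,g_3)$ with $i\notin\vt$, define
\begin{align*}
\delta(\vt)&:=\pr(\Gamma^0=\vt,\ \Gamma^1\ne\vt),\\
\delta_k(\vt)&:=\pr(\Gamma^0=\vt,\ \gamma_k^1\ne g_k),\\
\mu(\vt)&:=\pr(\Gamma^0=\vt,\ m^1=i).
\end{align*}
These vanish for the omitted tripods. By \eqref{eq:change}, the event $\{\Gamma^1=\vt\}$ is contained in $\{\Gamma^0=\vt\}$. Hence $\pi(\vt)=\pr(\Gamma^0=\vt)-s\,\delta(\vt)$, and so
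\begin{equation}\label{eq:pi}
\big(\pi(\vt)\log\pi(\vt)\big)''=\frac{\delta(\vt)^2}{\pi(\vt)},\qquad \pi(\vt)\ge(1-s)\,\delta(\vt).
\end{equation}
By \eqref{eq:change} again, every path that changes when $i$ is opened contains $i$ afterwards. So all three paths can change only if $m^1=i$. This gives $\sum_k\delta_k(\vt)\le2\delta(\vt)+\mu(\vt)$. Since also $\delta_k(\vt)\le\delta(\vt)$,
\begin{equation}\label{eq:squares}
\sum_{k=1}^3\delta_k(\vt)^2\ \le\ 2\delta(\vt)^2+\delta(\vt)\mu(\vt).
\end{equation}

\medskip
\noindent{\bf Step 3: Paths that avoid $i$.}
Fix $k$ and a path $g$ with $i\notin g$. Abbreviate $\alpha=\alpha_k(g)$ and $\beta=\beta_k(g)$. Let $\mathcal T$ be the set of tripods $\vt$ with $g_k=g$ and $i\notin\vt$.

By \eqref{eq:change}, the event $\{\gamma_k^1=g\}$ is contained in $\{\gamma_k^0=g\}$. Hence $u:=-\beta'/\beta\ge0$. Since $A^0\subseteq A^1$,
\begin{align*}
-\alpha'&=\pr(\gamma_k^0=g,\,A^0)-\pr(\gamma_k^1=g,\,A^1)\\
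&\le\pr(\gamma_k^0=g,\ A^0,\ \gamma^1_k\ne g)=\sum_{\vt\in\mathcal T}\delta_k(\vt).
\end{align*}
Moreover $\alpha\ge\sum_{\vt\in\mathcal T}\pi(\vt)$. Inserting these bounds in \eqref{eq:second} and maximizing each summand over $u$, we get
\begin{equation}\label{eq:path}
(\alpha\log\beta)''=-2\alpha'u-\alpha u^2\le\sum_{\vt\in\mathcal T}\big(2\delta_k(\vt)\,u-\pi(\vt)\,u^2\big)\le\sum_{\vt\in\mathcal T}\frac{\delta_k(\vt)^2}{\pi(\vt)}.
\end{equation}

\medskip
\noindent{\bf Step 4: Conclusion.}
Sum \eqref{eq:path} over $k$ and $g$, and apply \eqref{eq:pi} and \eqref{eq:squares}. This gives
\begin{equation}\label{eq:out}
\Psi_{\rm out}''\le\sum_{\vt\not\ni i}\frac{\sum_k\delta_k(\vt)^2-2\delta(\vt)^2}{\pi(\vt)}
\le\sum_{\vt\not\ni i}\frac{\delta(\vt)\mu(\vt)}{\pi(\vt)}
\le\sum_{\vt\not\ni i}\frac{\mu(\vt)}{1-s}\le\frac{M_i}{1-s}.
\end{equation}
In $\Psi_{\rm med}$, the terms with $j\neq i$ are affine in $s$. Therefore
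\begin{equation}\label{eq:med}
\Psi_{\rm med}''=h''(s)M_i=-\frac{M_i}{s}-\frac{M_i}{1-s}.
\end{equation}
Adding \eqref{eq:in}, \eqref{eq:out} and \eqref{eq:med} gives $\Psi''\le0$.\qed

\section{The three-path inequality: Proof of Theorem \ref{thm:three}}\label{sec:three}

We may assume $\pr(A)>0$. It suffices to prove \eqref{eq:three-phi}, since \eqref{eq:three} is the case $\phi\equiv1$.

\subsection{Bernoulli networks}
We keep the notation of Section \ref{sec:entropy}, with $p_v=\rho_v$ for vertices. For a tripod $\vt$ with median $v$, put
\[
W(\vt):=\Big(\kappa(p_v)\prod_{k=1}^3\beta_k(g_k)\,\phi(g_k)\Big)^{1/2}.
\]
By Proposition \ref{prop:entropy} and then Jensen's inequality,
\begin{equation}\label{eq:jensen}
\exp\Big(\tfrac12\,\E\Big[\sum_k\log\phi(\gamma_k)\,\Big|\,A\Big]\Big)
\le\exp\Big(\E\Big[\log\frac{W(\Gamma)}{\pi(\Gamma)}\,\Big|\,A\Big]\Big)
\le\frac1{\pr(A)}\sum_{\vt}W(\vt).
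\end{equation}

Fix $v\in V$. Let $a$, $b$ and $c$ range over the paths from $v$ to $x$, $y$ and $z$ respectively. Define
\[
f_3(a,b):=\begin{cases}\beta_3(a\cup b)\,\phi(a\cup b)&\text{if }a\cap b=\{v\},\\0&\text{otherwise.}\end{cases}
\]
Define $f_1(b,c)$ and $f_2(c,a)$ in the same way, using $\beta_1$ and $\beta_2$. A path from $x$ to $y$ through $v$ splits at $v$ in exactly one way. Hence $\sum f_3=b^\phi_{xy}(v)$, and likewise $\sum f_1=b^\phi_{yz}(v)$ and $\sum f_2=b^\phi_{zx}(v)$.

Every tripod with median $v$ has the form $(b\cup c,\,c\cup a,\,a\cup b)$, where any two of $a,b,c$ meet only in $v$. Lemma \ref{lem:lw} therefore gives
\[
\sum_{\vt\text{ with median }v}W(\vt)\ \le\ \sqrt{\kappa(p_v)\,b^\phi_{xy}(v)\,b^\phi_{yz}(v)\,b^\phi_{zx}(v)}.
\]
Summing over $v$ and using \eqref{eq:jensen} proves \eqref{eq:three-phi} for Bernoulli networks.

\subsection{General costs}
First suppose that each $\xi_e$ takes finitely many values. In this step ties are allowed, and they are broken by a fixed order on $E$.

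Replace $e$ by parallel copies, one for each finite value $t$ that $\xi_e$ takes with positive probability. Declare the copy with value $t$ open with probability $\pr(\xi_e=t\mid\xi_e\ge t)$, independently of everything else. Order all copies by value, breaking ties by the order on $E$, and use the ranks as costs. This is a Bernoulli network.

The smallest value of an open copy of $e$ has the law of $\xi_e$, where the minimum of the empty set is $\infty$. No other copy of $e$ can belong to the forest. Identifying parallel copies therefore maps the new forest to a forest with the law of $\cF$. Apply the Bernoulli case to the composition of $\phi$ with this identification. This gives \eqref{eq:three-phi}.

For arbitrary costs, truncate each finite cost to $[-j,j]$ and round it down to a multiple of $2^{-j}$. The event $A$ is unchanged. The finite costs are almost surely distinct, so almost surely the rounded costs give the same forest for all large $j$. Both sides of \eqref{eq:three-phi} are continuous functions of the law of the forest, which takes values in a finite set. Letting $j\to\infty$ completes the proof.\qed

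\section{Completing the proofs of the distance bounds}\label{sec:finish}

We first sum Theorem \ref{thm:three} over triples. Fix a nonempty set $U\subseteq V$ and a function $\phi$, and put
\begin{gather*}
S_3^U:=\sum_{x,y,z\in U}\pr(x\con y\con z),\qquad B(v):=\sum_{x,y\in U}b^\phi_{xy}(v),\\
\langle\log\phi\rangle:=\frac1{S_3^U}\sum_{x,y,z\in U}\E\big[\log\phi(\gamma_{xy});\,x\con y\con z\big].
\end{gather*}
For $U=V$ we have $S_3^U=S_3$.

\begin{prop}\label{prop:sum}
In every random network,
\[
S_3^U\exp\big(\tfrac32\langle\log\phi\rangle\big)\ \le\ \sum_{v\in V}\kappa(\rho_v)^{1/2}\,B(v)^{3/2}.
\]
\end{prop}
\begin{proof}
Sum \eqref{eq:three-phi} over those $x,y,z\in U$ with $\pr(x\con y\con z)>0$. On the left, use convexity of the exponential with the weights $\pr(x\con y\con z)/S_3^U$. By symmetry, each of the three paths contributes $\frac12\langle\log\phi\rangle$ to the exponent. On the right, apply Lemma \ref{lem:lw} to the sum over $x,y,z$ for each fixed $v$.
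\end{proof}

We use two choices of $\phi$. One is $\phi\equiv1$. The other is the reciprocal of the number of vertices of the path, written $\phi=1/N$. For the latter, $\sum_vb^\phi_{xy}(v)=\pr(x\con y)$.

\subsection{Transitive graphs}

\begin{proof}[Proof of Theorem \ref{thm:transitive}]
Take $U=V$ and $\phi=1/N$. Then $S_3=n^3$ and $\sum_vB(v)=n^2$. By transitivity, $B(v)=n$ for every $v$. Proposition \ref{prop:sum} reads
\[
n^3\exp\big(-\tfrac32\,\E\log N(X,Y)\big)\le n\cdot n^{3/2}.
\]
This is the second inequality of the theorem. The first is Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:prob}]
For (i) we may assume $n\geq2$. Let $q$ be the probability in question. Since $N(X,Y)\le n$, Theorem \ref{thm:transitive} gives $1/3\le(1/3-\eps)+q$.

For (ii), let $Z:=\log(N(X,Y)/n^{1/3})$. Since $\E Z\ge0$,
\[
\E Z^-\le\E Z^+\le\E\log\big(1+N(X,Y)/n^{1/3}\big)\le\log(1+K).
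\]
Now apply Markov's inequality to $Z^-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:susc}]
For (i), take $U=V$ and $\phi\equiv1$. By homogeneity $B(v)=D/|V|$. Proposition \ref{prop:sum} then gives $S_3\le\kappa(\rho)^{1/2}\,|V|\,(D/|V|)^{3/2}$, as required.

On a finite transitive graph, (ii) is the case $\rho=1$ of (i). Indeed, $S_3=|V|\,\E[|\cC(o)|^2]$ and $D=|V|\,\E\sum_{y\in\cC(o)}N(o,y)$.

On an infinite Cayley graph, apply \eqref{eq:three} to finite induced subgraphs that increase to the whole graph. Clusters are almost surely finite, so each probability in \eqref{eq:three} converges to its infinite-volume value. By \eqref{eq:bk}, the term indexed by $v$ is at most the infinite-volume probability $\pr(x\con v)$, which is summable in $v$. So \eqref{eq:three} holds in the Cayley graph. Set $x=o$, sum over $y$ and $z$, and translate each term so that $v$ moves to $o$. Lemma \ref{lem:lw} gives
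\[
\E\big[|\cC(o)|^2\big]\le\sum_{x,y,z}\sqrt{b_{xy}(o)\,b_{yz}(o)\,b_{zx}(o)}\le\Big(\sum_{x,y}b_{xy}(o)\Big)^{3/2}.
\]
Translating once more, $\sum_{x,y}b_{xy}(o)=\sum_{y,v}b_{oy}(v)=\E\sum_{y\in\cC(o)}N(o,y)$.
\end{proof}

\subsection{The lattice}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
Let $U=\{1,\dots,L\}^d$. We may assume that $\E\log N(x,y)<\infty$ for all $x,y\in U$. For $r\ge2L$, let $\gamma^r_{xy}$ and $N_r(x,y)$ refer to the MST of the box $\Lambda_r=[-r,r]^d\cap\bZ^d$, with the same costs. Let $B_r$ and $B$ be the functions defined above, for $\Lambda_r$ and $\bZ^d$ respectively, with $\phi=1/N$. Proposition \ref{prop:sum} in $\Lambda_r$ gives
\begin{equation}\label{eq:box}
L^{3d}\exp\big(-\tfrac32\,\E\log N_r(X,Y)\big)\le\sum_vB_r(v)^{3/2}.
\end{equation}

Let $x,y\in U$. If $\gamma_{xy}$ stays in $\Lambda_r$, then $\gamma^r_{xy}=\gamma_{xy}$ by Lemma \ref{lem:hered}. Almost surely this is the case for all large $r$. Otherwise $N(x,y)\ge r/2$, while $N_r(x,y)\le(2r+1)^d$. In both cases
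\[
0\le\log N_r(x,y)\le d\log\big(5N(x,y)\big).
\]
By dominated convergence, $\E\log N_r(X,Y)\to\E\log N(X,Y)$. Also,
\[
\sum_v|B_r(v)-B(v)|\le2\sum_{x,y\in U}\pr(\gamma^r_{xy}\ne\gamma_{xy})\longrightarrow0.
\]
So \eqref{eq:box} holds with $N$ and $B$ in place of $N_r$ and $B_r$.

We have $\sum_vB(v)=L^{2d}$. By translation invariance,
\[
B(v)\le\sum_{u\in U-U}\ \sum_{x\in\bZ^d}b^\phi_{x,x+u}(v)=\sum_{u\in U-U}\ \sum_{x\in\bZ^d}b^\phi_{0,u}(v-x)\le(2L)^d.
\]
Hence $\sum_vB(v)^{3/2}\le(2L)^{d/2}L^{2d}$. It follows that $\exp\big(\frac32\,\E\log N(X,Y)\big)\ge(L/2)^{d/2}$.
\end{proof}

\subsection{The Euclidean minimal spanning tree}

\begin{proof}[Proof of Theorem \ref{thm:euclid}]
For an integer $\ell$ with $\ell^d>n$, consider the complete graph on the grid $V=(\ell^{-1}\bZ/\bZ)^d$. Let each vertex be present with probability $\rho=n/\ell^d$. Let the cost of an edge be the distance between its endpoints plus an independent Uniform$[0,1/\ell]$ variable. This network is homogeneous.

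Let $Z_\ell$ be the number of present vertices. Then $S_k=\E Z_\ell^k$, so $S_3^2\ge S_2^3$ by Jensen's inequality. Since $|V|/\kappa(\rho)\ge n/\re$, Theorem \ref{thm:susc}(i) gives
\begin{equation}\label{eq:grid}
D\ge(n/\re)^{1/3}\,\E Z_\ell^2.
\end{equation}

As $\ell\to\infty$, the binomial variable $Z_\ell$ converges in law to $|\eta|$, and all of its moments stay bounded. Given $Z_\ell=k$, the present vertices, listed in random order, converge in law to $k$ independent uniform points. The pairwise distances of such points are almost surely distinct. Hence the order of the edge costs converges in law, and so does the tree. The sum of $N(x,y)$ over present $x,y$ is at most $Z_\ell^3$, so it is uniformly integrable. We may therefore pass to the limit in \eqref{eq:grid}.
\end{proof}

\subsection{Rank-one random graphs}
Take $U=V$ and $\phi\equiv1$. Then $B(i)$ is the expected number of ordered pairs $(x,y)$ with $i\in\gamma_{xy}$. We have $B(i)\ge1$ and $\sum_iB(i)=D$. The following comparison takes the place of transitivity. Below, $C_1$ and $C_2$ depend only on $K$.

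\begin{lem}\label{lem:compare}
Under Assumption \ref{ass:rank}, if $w_j\in[1/K,K]$, then $B(i)\le C_1(1+w_i^2)B(j)$ for all $i$.
\end{lem}
\begin{proof}
Assume $i\ne j$, and write $q_{ab}:=p_{ab}/(1-p_{ab})$. Only the order of the costs matters. So we take a configuration $G$ to be a graph together with an ordering of its edges, and write $\pr(G)$ for its probability.

Let $\Omega$ be the set of triples $(G,x,y)$ such that $j$ is isolated in $G$, $x\ne y$, and $i\in\gamma_{xy}$. By Lemma \ref{lem:hered}, a forest path that avoids $j$ is unchanged when the edges at $j$ are deleted. After this deletion, the configuration has the original law conditioned on $j$ being isolated. The probability of that event is $\prod_{a\neq j}(1+q_{ja})^{-1}\ge\re^{-K^3}$. Counting separately the pair $(i,i)$, the paths through $j$, and all other paths through $i$, we get
\begin{equation}\label{eq:split}
B(i)\le1+B(j)+\re^{K^3}\sum_{(G,x,y)\in\Omega}\pr(G).
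\end{equation}

Given $(G,x,y)\in\Omega$, detach from $i$ the one or two edges of $\gamma_{xy}$ that meet $i$. Attach them to $j$ instead, keeping their places in the order. If $x$ or $y$ equals $i$, replace it by $j$. Call the result $(G',x',y')$. This map is injective, because it is undone by moving all edges at $j$ back to $i$ and replacing an endpoint $j$ by $i$.

The image of $\gamma_{xy}$ lies in the minimal spanning forest of $G'$. Indeed, suppose the endpoints of one of its edges were joined by cheaper edges in $G'$. Identifying $j$ with $i$, we would find that the endpoints of the corresponding edge of $\gamma_{xy}$ are joined by cheaper edges in $G$, which is impossible. Thus $j\in\gamma_{x'y'}$ in $G'$.

The configurations $G$ and $G'$ have the same number of edges. So $\pr(G)/\pr(G')$ is a product of one or two ratios $q_{ia}/q_{ja}$, each of which is at most $K^3w_i$. Hence $\pr(G)\le(1+K^6w_i^2)\,\pr(G')$. By injectivity, the sum in \eqref{eq:split} is at most $(1+K^6w_i^2)B(j)$. Since $B(j)\ge1$, the lemma follows.
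\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
At least $n/K$ vertices have weight in $[1/K,K]$. One of them, say $j$, satisfies $B(j)\le KD/n$. The same assumption gives $\sum_iw_i^3\ge n/K^4$. By Proposition \ref{prop:sum} and Lemma \ref{lem:compare},
\[
S_3\le\sum_iB(i)^{3/2}\le\Big(\frac{C_1KD}{n}\Big)^{3/2}\sum_i(1+w_i^2)^{3/2}\le C_2\Big(\frac Dn\Big)^{3/2}\sum_iw_i^3.
\]
This is the first claim, with $c=C_2^{-2/3}$. For the second, use $S_3\ge\theta^3n^3/2$ and
\[
\E\big[N(X,Y)\,\big|\,X\con Y\big]=D/S_2\ge D/n^2.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABGM} L.~Addario-Berry, N.~Broutin, C.~Goldschmidt and G.~Miermont, \emph{The scaling limit of the minimum spanning tree of the complete graph}, Ann. Probab. 45 (2017).

\bibitem{ABR} L.~Addario-Berry, N.~Broutin and B.~Reed, \emph{Critical random graphs and the structure of a minimum spanning tree}, Random Structures Algorithms 35 (2009).

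\bibitem{AS} L.~Addario-Berry and S.~Sen, \emph{Geometry of the minimal spanning tree of a random $3$-regular graph}, arXiv:1810.03802.

\bibitem{ABNW} M.~Aizenman, A.~Burchard, C.~M.~Newman and D.~B.~Wilson, \emph{Scaling limits for minimal and random spanning trees in two dimensions}, Random Structures Algorithms 15 (1999).

\bibitem{AN} M.~Aizenman and C.~M.~Newman, \emph{Tree graph inequalities and critical behavior in percolation models}, J. Stat. Phys. 36 (1984).

\bibitem{BK} I.~Benjamini and G.~Kozma, \emph{Loop-erased random walk on a torus in dimensions 4 and above}, Comm. Math. Phys. 259 (2005).

\bibitem{vdBK} J.~van den Berg and H.~Kesten, \emph{Inequalities with applications to percolation and reliability}, J. Appl. Probab. 22 (1985).

\bibitem{BS} S.~Bhamidi and S.~Sen, \emph{Geometry of the minimal spanning tree in the heavy-tailed regime: new universality classes}, arXiv:2009.10696.

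\bibitem{BSW} S.~Bhamidi, S.~Sen and X.~Wang, \emph{Continuum limit of critical inhomogeneous random graphs}, arXiv:1404.4118.

\bibitem{BBN} A.~Blanc-Renaudie, N.~Broutin and A.~Nachmias, \emph{The scaling limit of critical hypercube percolation}, preprint (2024).

\bibitem{BBCHS} L.~A.~Braunstein, S.~V.~Buldyrev, R.~Cohen, S.~Havlin and H.~E.~Stanley, \emph{Optimal paths in disordered complex networks}, Phys. Rev. Lett. 91 (2003).

\bibitem{BDW} N.~Broutin, T.~Duquesne and M.~Wang, \emph{Limits of multiplicative inhomogeneous random graphs and L\'evy trees: limit theorems}, Probab. Theory Related Fields 181 (2021).

\bibitem{Cai} G.~Cai, \emph{A quadratic ancestor inequality for spanning trees}, arXiv:2610.22180.

\bibitem{Fri} E.~Friedgut, \emph{Hypergraphs, entropy, and inequalities}, Amer. Math. Monthly 111 (2004).

\bibitem{GPS} C.~Garban, G.~Pete and O.~Schramm, \emph{The scaling limits of the minimal spanning tree and invasion percolation in the plane}, arXiv:1309.0269.

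\bibitem{Gla} N.~Gladkov, \emph{Percolation inequalities and decision trees}, arXiv:2408.08457.

\bibitem{GZ} N.~Gladkov and A.~Zimin, \emph{Bond percolation does not simulate site percolation}, preprint (2024).

\bibitem{HHM} P.~Hayden, M.~Headrick and A.~Maloney, \emph{Holographic mutual information is monogamous}, Phys. Rev. D 87 (2013).

\bibitem{HH} M.~Heydenreich and R.~van der Hofstad, \emph{Random graph asymptotics on high-dimensional tori II: volume, diameter and mixing time}, Probab. Theory Related Fields 149 (2011).

\bibitem{JR} T.~S.~Jackson and N.~Read, \emph{Theory of minimum spanning trees}, I and II, arXiv:0902.3651 and arXiv:0909.5343.

\bibitem{LW} L.~H.~Loomis and H.~Whitney, \emph{An inequality related to the isoperimetric inequality}, Bull. Amer. Math. Soc. 55 (1949).

\bibitem{LPS} R.~Lyons, Y.~Peres and O.~Schramm, \emph{Minimal spanning forests}, Ann. Probab. 34 (2006).

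\bibitem{Saf} O.~Safsafi, \emph{The diameter of the minimum spanning tree of the complete graph with inhomogeneous random weights}, arXiv:2012.01664.

\bibitem{SM} S.~M.~Sweeney and A.~A.~Middleton, \emph{Minimal spanning trees at the percolation threshold: a numerical calculation}, arXiv:1307.0043.

\bibitem{MSF} \emph{The minimal spanning forest is disconnected in high dimensions}, arXiv:2612.09960.

\end{thebibliography}

\end{document}
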